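\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\claimqed}{\hfill$\triangleleft$}

\title[Balls of mixing representations]{Conjugacy between the unit balls of mixing representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B05, 22D10, 57N20, 46B80}
\keywords{Weakly compact ball, mixing representation, topological conjugacy, von Neumann dimension, Bing shrinking}

\begin{document}

\begin{abstract}
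For every countably infinite group $\Gamma$, we show that the shifts on the unit balls of the spaces $\ell_p(\Gamma,\R^n)$, in the product topology, are conjugate for all $n$ and all finite $p$. This answers in the negative the topological version of a question of Gromov. If $\Gamma$ has no nontrivial finite normal subgroup, we show that the weakly compact ball of a nonzero separable orthogonal representation is conjugate to that of the regular representation if and only if the representation is mixing. So von Neumann dimension, spectral type and weak containment cannot be recovered from this dynamical system. The conjugacies are restrictions of equivariant norm-preserving homeomorphisms between the whole Hilbert spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countably infinite group. By a \emph{representation} we mean a real separable Hilbert space $H$ on which $\Gamma$ acts by linear isometries. Unitary representations are included, by forgetting the complex structure. The balls
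\[
B_r(H)=\{x\in H:\|x\|\le r\},\qquad B(H)=B_1(H),
\]
will always carry the weak topology. They are compact metrizable spaces on which $\Gamma$ acts by homeomorphisms, and their subsystems are known as Hilbert-representable systems \cite{GlasnerWeiss}. A \emph{conjugacy} is an equivariant homeomorphism. If the action is ignored there is nothing to classify, since $B(H)$ is a Hilbert cube whenever $H$ is infinite-dimensional \cite{Keller}. Our concern is how much of the representation is remembered by the conjugacy class of $B(H)$.

Gromov \cite[\S1.6]{Gromov} proposed to study isometric actions on Banach spaces through such dynamical systems. The basic examples are the unit balls of $\ell_p(\Gamma,\R^n)$, with the shift action and the product topology. For $p=\infty$ and $\Gamma$ amenable, the number $n$ is the mean dimension of the system, so it is a conjugacy invariant. Gromov asked for the mean dimension when $p<\infty$ \cite[p.~340]{Gromov}, and Tsukamoto \cite{Tsukamoto} showed that it is zero. Gournay \cite{GournayHolder} pointed out that, for fixed $n$, the Mazur maps are conjugacies between the balls with different finite exponents, and found an obstruction to H\"older conjugacy. As for the role of $n$, Gromov asked whether $\ell_p(\Gamma,\R^n)$ and $\ell_p(\Gamma,\R^m)$ can be $\Gamma$-isomorphic only when $n=m$ \cite[p.~353]{Gromov}. For linear isomorphisms and $p=2$ this follows from the theory of von Neumann dimension, and positive answers for other exponents were given by Gournay \cite{GournayDim} and Hayes \cite{Hayes} by means of $\ell_p$-dimensions. Gournay's dimension is computed from the ball with its product topology, but it also involves a particular pseudometric, and its invariance is proved under a Lipschitz condition. These works leave undecided the topological version of the question, namely whether the dynamical system alone determines $n$. We show that it does not, and that it forgets much more than $n$.

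A representation $H$ is \emph{mixing} if $\ip{gx}{y}\to0$ as $g\to\infty$ in $\Gamma$, for all $x,y\in H$. We call it \emph{full} if, for every finite normal subgroup $F$ of $\Gamma$, every irreducible real representation of $F$ occurs in $H$. When the only such subgroup is the trivial one, this just says that $H\ne0$. Nonzero multiples of the regular representation $\ell_2(\Gamma)$ are always mixing and full. A \emph{norm-preserving conjugacy} from $H$ to $H'$ is an equivariant bijection $f:H\to H'$ with $\|f(x)\|=\|x\|$ for all $x$, which restricts to a homeomorphism $B_r(H)\to B_r(H')$ for every $r>0$. Such a map is also a homeomorphism for the norm topologies, because weak convergence together with convergence of the norms implies norm convergence.

\begin{theorem}\label{thm:main}
For every full mixing representation $H$ there is a norm-preserving conjugacy from $H$ to $\ell_2(\Gamma)$. In particular, $B(H)$ is conjugate to $B(\ell_2(\Gamma))$.
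\end{theorem}

\begin{corollary}\label{cor:lp}
Let $1\le p,q<\infty$ and let $V,W$ be nonzero finite-dimensional real normed spaces. There is an equivariant norm homeomorphism $f:\ell_p(\Gamma,V)\to\ell_q(\Gamma,W)$ such that $\|f(x)\|_q^q=\|x\|_p^p$ for all $x$, and which restricts to a conjugacy between the unit balls with their product topologies.
\end{corollary}

\begin{proof}
Choose a Euclidean norm $|\cdot|$ on $V$, and apply in each coordinate the homeomorphism $v\mapsto\|v\|^{p/2}v/|v|$, $0\mapsto0$, of $V$. This gives an equivariant bijection from $\ell_p(\Gamma,V)$ to $\ell_2(\Gamma,\R^{\dim V})$ that takes $\|\cdot\|_p^p$ to $\|\cdot\|_2^2$ and is a homeomorphism for the product topologies. Do the same for $W$, and join the two Hilbert spaces by Theorem~\ref{thm:main}. The resulting map and its inverse are norm continuous, since in all these spaces coordinatewise convergence and convergence of the norms imply norm convergence.
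\end{proof}

\begin{corollary}\label{cor:iff}
Suppose that $\Gamma$ has no nontrivial finite normal subgroup, and let $H\neq0$ be a representation. Then $B(H)$ is conjugate to $B(\ell_2(\Gamma))$ if and only if $H$ is mixing.
\end{corollary}

\begin{proof}
One implication is Theorem~\ref{thm:main}. For the other, all orbits of $B(\ell_2(\Gamma))$ converge to one and the same point as $g\to\infty$. If this holds in $B(H)$, the point must be $0$, so $H$ is mixing.
\end{proof}

For such groups, then, all nonzero closed invariant subspaces of $\ell_2(\Gamma,\R^n)$ have conjugate balls, whatever their von Neumann dimensions. For $\Gamma=\Z$, any unitary operator on a nonzero separable Hilbert space whose spectral measures have Fourier coefficients tending to zero is conjugate on the ball to the bilateral shift, even if its spectrum is singular or is a small arc. A nonabelian free group has a mixing representation with almost invariant vectors \cite{Haagerup}, and its ball is conjugate to that of the regular representation, which has none. Fullness cannot be omitted from Theorem~\ref{thm:main}, as is shown by $\Z\times\Z/2$ acting on $\ell_2(\Z)$ through the first factor. We do not classify the mixing representations that are not full.

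The preservation of the norm in Theorem~\ref{thm:main} is in fact forced by the dynamics.

\begin{proposition}\label{prop:automatic}
Every conjugacy between the unit balls of two nonzero mixing representations preserves the norm.
\end{proposition}

\begin{proof}
Call $x_1,\dots,x_k\in B(H)$ \emph{compatible} if there are $z_n\in B(H)$ and $g_{i,n}\in\Gamma$ with $g_{i,n}^{-1}g_{j,n}\to\infty$ for $i\ne j$ and $g_{i,n}^{-1}z_n\to x_i$ weakly for each $i$. Conjugacies respect this notion. Put $\sigma=\sum_i\|x_i\|^2$ and $y_n=\sum_ig_{i,n}x_i$. By mixing, $\|y_n\|^2\to\sigma$ and $g_{i,n}^{-1}y_n\to x_i$ weakly. If $\sigma\le1$, then $z_n=y_n/\max\{1,\|y_n\|\}$ shows compatibility. Conversely, compatibility gives $\sigma=\lim\ip{z_n}{y_n}\le\sqrt\sigma$. So compatibility means $\sigma\le1$.

Now $\|y\|^2\le1/k$ if and only if $k$ copies of $y$ are compatible. For $1\le j\le k$, we have $\|x\|^2\le j/k$ if and only if $x$ and $k-j$ copies of $y$ are compatible for every such $y$. All these inequalities are therefore invariant under conjugacies.
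\end{proof}

We obtain Theorem~\ref{thm:main} together with the following absorption property.

\begin{theorem}\label{thm:absorption}
Let $K$ and $H$ be mixing representations, with $H$ full. The projection $B(K\oplus H)\to B(H)$ is a uniform limit of conjugacies.
\end{theorem}

Let $\Lambda=\ell_2(\Gamma\times\N)$ be the regular representation with infinite multiplicity. The work lies in proving Theorem~\ref{thm:absorption} when $K=\Lambda$ and when $H=\Lambda$. Comparing two spaces through their product in this way, by Bing's shrinking method \cite{Bing}, is the pattern of the Edwards--Toru\'nczyk theory of the Hilbert cube \cite{Torunczyk,vanMill}. The difficulty here is that the shrinking homeomorphisms must commute with $\Gamma$, although $K$ and $H$ may admit no nonzero linear intertwiner.

In Section~\ref{sec:flows} we introduce a class of equivariant norm-preserving flows. In Section~\ref{sec:infinite} they are used to shrink the fibers of the projection when the target has infinite multiplicity. The $K$-component is passed along a chain of norm-preserving maps, each involving a new summand, until its initial value is forgotten. Chains of this kind, with a contraction estimate for the transmitted remainder, were used by Avil\'es \cite{Aviles} to construct homeomorphisms between balls in the absence of a group action. That repeated weak interactions with new copies of a system produce dissipation is a familiar principle for open quantum systems \cite{AttalPautrat}. In Section~\ref{sec:dispersed} we show that a full mixing representation contains approximate copies of one of infinite multiplicity, and in Section~\ref{sec:general} we transfer the flows to these copies and prove both theorems.

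Throughout, direct sums are orthogonal, $P_E$ is the orthogonal projection onto a subspace $E$, and $1$ is the neutral element of $\Gamma$. The standard basis of $\Lambda$ is $(e_{g,i})$, with $\gamma e_{g,i}=e_{\gamma g,i}$.

\section{The local flows}\label{sec:flows}

Let $Z$ be a mixing representation, $E$ a finite-dimensional Euclidean space and $J:E\to Z$ a linear isometry. The operators
\[
G_J(g)=J^*gJ:E\longrightarrow E
\]
have norm at most $1$ and tend to $0$ as $g\to\infty$.

\begin{lemma}\label{lem:count}
Let $\delta>0$, and let $D\subset\Gamma$ be a finite symmetric set containing $1$ such that $\|G_J(g)\|\le\delta^2/2$ for $g\notin D$. For each $z\in B(Z)$ there are at most $2|D|/\delta^2$ elements $g$ with $\|J^*g^{-1}z\|>\delta$.
\end{lemma}

\begin{proof}
In a nonempty finite set $A$ of such elements, take a maximal family $g_1,\dots,g_k$ with $g_i^{-1}g_j\notin D$ for $i\ne j$. Then $|A|\le k|D|$. Choose unit vectors $u_i\in g_iJ(E)$ with $\ip z{u_i}>\delta$. We have
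\[
k^2\delta^2<\Big\|\sum_iu_i\Big\|^2\le k+k^2\delta^2/2,
\]
so $k<2/\delta^2$.
\end{proof}

A \emph{generator} on $E$ is a locally Lipschitz map $Y:E\to E$ that vanishes on a neighborhood of $0$ and satisfies $\ip{Y(\xi)}{\xi}=0$ for all $\xi$. It defines the vector field
\[
X_J(z)=\sum_{g\in\Gamma}gJ\,Y(J^*g^{-1}z)\qquad(z\in Z).
\]
By Lemma~\ref{lem:count} and rescaling, the number of nonzero terms is bounded on bounded sets. Hence $X_J$ is Lipschitz in norm on bounded sets. It is equivariant, and $\ip{X_J(z)}{z}=0$. So it has a flow $\Phi_J^s$, defined for all $s\in\R$, which is equivariant and preserves the norm. This flow depends continuously on the data, even when the representation is allowed to vary.

\begin{proposition}\label{prop:stability}
Let $Y$ be a generator on $E$, and let $J_n:E\to Z_n$ and $J:E\to Z$ be isometries into mixing representations such that $G_{J_n}\to G_J$ uniformly on $\Gamma$. Suppose that $z_n\in B(Z_n)$ and $z\in B(Z)$ satisfy
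\[
J_n^*g^{-1}z_n\longrightarrow J^*g^{-1}z\qquad(g\in\Gamma).
\]
Then the same holds for $\Phi_{J_n}^s(z_n)$ and $\Phi_J^s(z)$, for every $s\in\R$.
\end{proposition}

\begin{proof}
Take $\delta>0$ such that $Y(\xi)=0$ for $\|\xi\|\le\delta$, and put $\xi_n(s,g)=J_n^*g^{-1}\Phi^s_{J_n}(z_n)$. After discarding finitely many $n$, a single set $D$ serves in Lemma~\ref{lem:count} for $J$ and for all $J_n$. So there is $\nu$ such that
\begin{equation}\label{eq:sparse}
\|\xi_n(s,g)\|\le1\quad\text{and}\quad\bigl|\{g:\|\xi_n(s,g)\|>\delta\}\bigr|\le\nu\qquad(s\in\R).
\end{equation}
The flow equation gives
\begin{equation}\label{eq:integral}
\xi_n(s,g)=\xi_n(0,g)+\int_0^s\sum_{\gamma\in\Gamma}G_{J_n}(g^{-1}\gamma)\,Y(\xi_n(r,\gamma))\,dr.
\end{equation}
In particular the functions $\xi_n(\cdot,g)$ are uniformly Lipschitz. Hence every subsequence has a further subsequence that converges at every $(s,g)$ to a function $\xi$, which is continuous in $s$ and also satisfies \eqref{eq:sparse}.

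Fix $g$ and $\eta>0$. For $\gamma$ outside some finite set and $n$ large, both $G_J(g^{-1}\gamma)$ and $G_{J_n}(g^{-1}\gamma)$ have norm less than $\eta$. These $\gamma$ contribute at most $\nu\eta\max_{\|\zeta\|\le1}\|Y(\zeta)\|$ to the integrand. We can therefore pass to the limit, and $\xi$ satisfies \eqref{eq:integral} with $G_J$ in place of $G_{J_n}$ and with $\xi(0,g)=J^*g^{-1}z$.

The function $\xi'(s,g)=J^*g^{-1}\Phi_J^s(z)$ satisfies \eqref{eq:sparse} and the same equation. If $\lambda$ is a Lipschitz constant for $Y$ on the unit ball, then $d(s)=\sup_g\|\xi(s,g)-\xi'(s,g)\|$ satisfies $d(s)\le2\nu\lambda\,|\int_0^sd(r)\,dr|$. By Gronwall's inequality $\xi=\xi'$. Since the subsequence was arbitrary, the result follows.
\end{proof}

When $E$ is a subspace of $Z$ and $J$ is the inclusion, we call $\Phi_J^s$ an \emph{elementary map} of $Z$. Replacing $Y$ by $sY$, we may assume that $s=1$. We may also enlarge $E$ at will, because replacing $Y$ by $Y\circ P_E$ on a larger finite-dimensional subspace does not change the vector field. Since $E$ can thus be made to contain any given vector, Proposition~\ref{prop:stability} with $J_n=J$ shows that elementary maps are weakly continuous on $B(Z)$. By rescaling they are weakly continuous on every ball, and so are their inverses.

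A finite composition of elementary maps will be called \emph{admissible}. We have shown that admissible maps are norm-preserving conjugacies. An admissible map of $Z$, extended by the identity on another mixing representation $Z'$, is an admissible map of $Z\oplus Z'$.

All our generators will come from the following construction. Let $C,K,S$ be mixing representations, with finite-dimensional subspaces $E_C,E_K,E_S$. Let $T$ be a locally Lipschitz map on $E_C$, vanishing near $0$, whose values are linear operators $K\to S$ that vanish on $E_K^\perp$ and have range in $E_S$. We call
\[
L(c)=\sum_{g\in\Gamma}g\,T(P_{E_C}g^{-1}c)\,g^{-1}\qquad(c\in C)
\]
a \emph{coupling} from $K$ to $S$ controlled by $C$. Each $L(c)$ has finite rank, and $L(gc)=gL(c)g^{-1}$. By Lemma~\ref{lem:count}, $L$ is bounded and Lipschitz on $B(C)$ for the operator norm. Moreover,
\begin{equation}\label{eq:strong}
\begin{gathered}
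\text{if $c_n\to c$ weakly in $B(C)$, then}\\
\text{$L(c_n)\to L(c)$ and $L(c_n)^*\to L(c)^*$ in the strong operator topology.}
\end{gathered}
\end{equation}
Indeed, each term of the sum converges in norm and the number of nonzero terms is bounded, while the term with index $g$, applied to $y\in K$, has norm at most a constant times $\|P_{E_K}g^{-1}y\|$, which tends to $0$ as $g\to\infty$. The argument for adjoints is the same. Finitely many couplings $L_i$ from $K$ to $S_i$, all controlled by $C$, combine into a coupling $(L_1,\dots,L_l)$ from $K$ to $S_1\oplus\dots\oplus S_l$.

A coupling gives the system
\begin{equation}\label{eq:linear}
\dot t=-L(c)^*m,\qquad\dot c=0,\qquad\dot m=L(c)t
\end{equation}
on $K\oplus C\oplus S$. Its flow consists of elementary maps, the generator being
\[
Y(t,c,m)=(-T(c)^*m,\,0,\,T(c)t)\quad\text{on }E_K\oplus E_C\oplus E_S.
\]
In the same way, if $C=K$, then the flow of
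\begin{equation}\label{eq:nonlinear}
\dot t=-L(t)^*m,\qquad\dot m=L(t)t
\end{equation}
consists of elementary maps of $K\oplus S$.

The value of a coupling at one nonzero point is restricted only by the stabilizer of that point, which is finite by mixing.

\begin{lemma}\label{lem:prescribe}
Let $c_0\in C\setminus\{0\}$ have stabilizer $F$, and let $T_0:K\to S$ be an $F$-equivariant bounded operator of finite rank. There is a Lipschitz function $\beta:\R\to[0,1]$, vanishing near $0$, such that the coupling
\[
L(c)=\frac1{|F|}\sum_{g\in\Gamma}\beta(\ip c{gc_0})\,gT_0g^{-1}
\]
satisfies $L(c_0)=T_0$.
\end{lemma}

\begin{proof}
For $g\notin F$ we have $\ip{c_0}{gc_0}<\|c_0\|^2$, and these numbers tend to $0$. So they are bounded above by some $\theta$ with $0<\theta<\|c_0\|^2$. Take $\beta=0$ on $(-\infty,\theta]$ and $\beta(\|c_0\|^2)=1$.
\end{proof}

\section{The construction in infinite multiplicity}\label{sec:infinite}

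We say that a mixing representation $S$ is \emph{ample} if it is isomorphic to $S\oplus S\oplus\cdots$ and every irreducible real representation of every finite subgroup of $\Gamma$ occurs in it. For example, $\Lambda$ is ample. We shall freely identify an ample $S$ with a finite sum of copies of itself. If $F$ is a finite subgroup and $W$ is a finite-dimensional $F$-invariant subspace of a representation $K$, then ampleness provides an $F$-equivariant operator $T_0:K\to S$ with kernel $W^\perp$. The aim of this section is the following.

\begin{proposition}\label{prop:model}
Let $K$ be mixing and $S$ ample, and suppose that $K=\Lambda$ or $S=\Lambda$. For every finite-dimensional subspace $K_0\subset K$ and every $\eps>0$ there is an admissible map $\Phi$ of $K\oplus S$ such that
\[
\|P_{K_0}\Phi(t,m)-P_{K_0}\Phi(t',m)\|\le\eps
\]
whenever $(t,m)$ and $(t',m)$ belong to $B(K\oplus S)$.
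\end{proposition}

We shall treat separately the cases in which a certain component $c$ of $m$ is weakly close to $0$ and weakly far from $0$. In the second case $c$ breaks the symmetry, so it can control a linear exchange between $K$ and the rest of $S$.

\begin{lemma}\label{lem:erase}
Let $K$ and $C$ be mixing and $S$ ample. Let $Q\subset B(C)\setminus\{0\}$ be weakly compact, $w_1,\dots,w_k\in K$ and $\eta>0$. There is an admissible map $A$ of $K\oplus C\oplus S$ that leaves the $C$-component unchanged and satisfies
\[
|\ip{A(t,c,m)-A(t',c,m)}{w_i}|\le\eta\|t-t'\|
\]
for all $c\in Q$, $t,t'\in K$, $m\in S$ and $i\le k$.
\end{lemma}

\begin{proof}
Fix $c_0\in Q$, with stabilizer $F$, and let $W$ be the span of the $F$-orbits of the $w_i$. Take an $F$-equivariant $T_0:K\to S$ with kernel $W^\perp$. The range of $T_0^*$ is $W$, so $w_i=T_0^*y_i$ for some $y_i\in S$. Let $L_{c_0}$ be the coupling of Lemma~\ref{lem:prescribe}. By \eqref{eq:strong}, the inequalities $\|L_{c_0}(c)^*y_i-w_i\|<\eta$ hold for all $c$ in a weak neighborhood of $c_0$ in $B(C)$. Cover $Q$ by finitely many of these neighborhoods and combine the corresponding couplings. After multiplying by a positive constant, we have a coupling $L$ from $K$ to $S$ such that $\|L(c)\|\le1$ on $B(C)$ and, for $c\in Q$, each $w_i$ is at distance less than $\eta$ from the range of $L(c)^*$. That is,
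\[
\|P_{\ker L(c)}w_i\|<\eta\qquad(c\in Q,\ i\le k).
\]

Consider the self-adjoint contractions
\[
R(c)=\cos\sqrt{L(c)^*L(c)}=\sum_{n=0}^\infty\frac{(-L(c)^*L(c))^n}{(2n)!}\qquad(c\in B(C)).
\]
Since $\|L(c)\|\le1$, the numbers $\|R(c)^Nw_i\|$ decrease to $\|P_{\ker L(c)}w_i\|$ as $N\to\infty$. By \eqref{eq:strong} they are weakly continuous functions of $c$. By compactness there is $N$ such that $\|R(c)^Nw_i\|<\eta$ for all $c\in Q$ and $i\le k$.

In \eqref{eq:linear} we have $\ddot t=-L(c)^*L(c)t$ and $\dot t(0)=-L(c)^*m$. So the time-one map changes $t$ to $R(c)t$ plus a vector that depends only on $c$ and $m$. Write $S$ as a sum of $N$ copies of itself, and let $A$ consist of $N$ such steps, the $n$-th of which uses the $n$-th copy. Each copy is untouched until its turn comes. Thus the $K$-component of $A(t,c,m)-A(t',c,m)$ is $R(c)^N(t-t')$, and the estimate follows.
\end{proof}

When there is no such control, $t$ has to control the coupling itself. For this we need only consider the initial condition $m=0$.

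\begin{lemma}\label{lem:emit}
Let $K$ be mixing and $S$ ample, and suppose that $K=\Lambda$ or $S=\Lambda$. For every weak neighborhood $U$ of $0$ in $B(K)$ there is an admissible map $\Theta$ of $K\oplus S$ such that $P_K\Theta(t,0)\in U$ for all $t\in B(K)$.
\end{lemma}

\begin{proof}
Let $L$ be a coupling from $K$ to $S$ controlled by $K$. For $t\in B(K)$, let $(t(s),m(s))$ be the solution of \eqref{eq:nonlinear} that starts at $(t,0)$, and put $f_\tau(t)=t(\tau)$. Using a new copy of $S$ at each step, we obtain for every $N$ an admissible map $\Theta$ with $P_K\Theta(t,0)=f_\tau^N(t)$. So it is enough to find $L$, $\tau$ and $N$ with $f_\tau^N(B(K))\subset U$.

Since $L$ is bounded and Lipschitz on $B(K)$, we have $m(s)=O(s)$ and then $t(s)=t+O(s^2)$. Substituting in \eqref{eq:nonlinear}, and using that the norm is preserved, we get
\begin{equation}\label{eq:taylor}
\begin{gathered}
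m(\tau)=\tau L(t)t+O(\tau^3),\qquad f_\tau(t)=t-\tfrac{\tau^2}2L(t)^*L(t)t+O(\tau^4),\\
\|f_\tau(t)\|^2=\|t\|^2-\|m(\tau)\|^2,
\end{gathered}
\end{equation}
uniformly for $t\in B(K)$ and $0<\tau\le1$. In both cases below we choose a number $\delta>0$ and write $b(r)=\max\{|r|-\delta,0\}$.

\medskip
\noindent\textbf{Claim 1.} Suitable $L$, $\tau$ and $N$ exist if $S=\Lambda$.

\smallskip
\noindent\emph{Proof of Claim 1.}
Choose $v_1,\dots,v_k\in K$ and $\delta>0$ so that $U$ contains every $t\in B(K)$ with $|\ip t{v_i}|\le2\delta$ for all $i$. Define a coupling $L$ and a function $\Psi$ by
\[
L(t)y=\sum_{g\in\Gamma}\sum_{i\le k}b(\ip t{gv_i})\ip y{gv_i}\,e_{g,i},\qquad
\Psi(t)=\sum_{g\in\Gamma}\sum_{i\le k}\psi(\ip t{gv_i}),
\]
where $\psi(r)=\int_0^rb(u)^2u\,du$. The function $\psi$ is even, nondecreasing in $|r|$, and positive exactly for $|r|>\delta$. It satisfies $\psi(r)\le r\psi'(r)=b(r)^2r^2$. The sum defining $\Psi$ is locally finite for the norm topology, and
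\[
\nabla\Psi(t)=L(t)^*L(t)t,\qquad\Psi(t)\le\|L(t)t\|^2.
\]
In particular $\nabla\Psi$ is bounded and Lipschitz on $B(K)$. By \eqref{eq:taylor} there is a constant $a$ such that
\[
\Psi(f_\tau(t))\le\Psi(t)+a\tau^4,\qquad\|f_\tau(t)\|^2\le\|t\|^2-\tau^2\Psi(t)+a\tau^4.
\]
Put $t_j=f_\tau^j(t)$. The second inequality gives $\tau^2\sum_{j<N}\Psi(t_j)\le1+aN\tau^4$, and the first gives $\Psi(t_N)\le\Psi(t_j)+aN\tau^4$ for $j<N$. Therefore
\[
\Psi(t_N)\le\frac{1+aN\tau^4}{N\tau^2}+aN\tau^4.
\]
With $\tau=N^{-1/3}$ and $N$ large, the right side is less than $\psi(2\delta)$. Then $t_N\in U$. \claimqed

\medskip
\noindent\textbf{Claim 2.} Suitable $L$, $\tau$ and $N$ exist if $K=\Lambda$.

\smallskip
\noindent\emph{Proof of Claim 2.}
Choose $k$ and $0<\delta\le1/2$ so that $U$ contains every $t\in B(\Lambda)$ with $|t_{g,i}|\le2\delta$ for all $(g,i)$ in $I=\Gamma\times\{1,\dots,k\}$. Put
\[
\Xi(t)=\sum_{(g,i)\in I}\max\{t_{g,i}^2-\delta^2,0\}\le1.
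\]
If $\Xi(t)\le3\delta^2$, then $t\in U$. The sum has at most $\delta^{-2}$ nonzero terms, so if $\Xi(t)>3\delta^2$, then some translate of $t$ lies in the weakly compact set
\[
Q=\Bigl\{t\in B(\Lambda):\max_{i\le k}t_{1,i}^2\ge\delta^2+3\delta^4\Bigr\}.
\]
Let $M(t)$ be the diagonal operator on $\Lambda$ with entries $b(t_{g,i})$ on $I$ and $0$ elsewhere. Note that $M(gt)=gM(t)g^{-1}$.

Fix $t_0\in Q$, with stabilizer $F$, and let $W$ be the span of the vectors $e_{g,i}$ with $g\in F$ and $i\le k$. Take an $F$-equivariant $T_0:\Lambda\to S$ with kernel $W^\perp$, and let $L_{t_0}$ be given by Lemma~\ref{lem:prescribe}. Then
\[
L_{t_0}(t)M(t)=\frac1{|F|}\sum_{g\in\Gamma}\beta(\ip{g^{-1}t}{t_0})\,g\,T_0M(g^{-1}t)\,g^{-1}
\]
is again a coupling, because $T_0M(\xi)$ vanishes on $W^\perp$ and depends only on $P_W\xi$. The vector $L_{t_0}(t)M(t)t$ is nonzero at $t=t_0$, since $P_WM(t_0)t_0\ne0$. By \eqref{eq:strong} it is weakly continuous in $t$, so its norm is weakly lower semicontinuous. By compactness, finitely many of these couplings combine into a coupling $L(t)=L'(t)M(t)$, with $L'$ bounded on $B(\Lambda)$, such that $\|L(t)t\|\ge\kappa$ on $Q$ for some $\kappa>0$. By equivariance this inequality holds whenever $\Xi(t)>3\delta^2$. By \eqref{eq:taylor} we can fix $\tau$ so that $\|m(\tau)\|\ge\kappa\tau/2$ for all such $t$.

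Along the flow we have $\dot t=-M(t)L'(t)^*m$. So the coordinates outside $I$ are constant, and those in $I$ satisfy $|\dot t_{g,i}|\le\mathrm{const}\cdot b(t_{g,i})$. By Gronwall's inequality, a coordinate in $I$ either is constant with a value in $[-\delta,\delta]$, or never enters that interval. Consequently
\[
\Xi(f_\tau(t))-\Xi(t)=\|f_\tau(t)\|^2-\|t\|^2=-\|m(\tau)\|^2.
\]
Thus $\Xi$ never increases under $f_\tau$, and it drops by at least $\kappa^2\tau^2/4$ at each step while it exceeds $3\delta^2$. Any $N>4/(\kappa\tau)^2$ will do. \claimqed

\medskip
The two claims prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Write $S=C\oplus S'$, where $C$ and $S'$ are copies of $S$. By Lemma~\ref{lem:emit} there is an admissible map $\Theta$ of $K\oplus C$ such that $\varphi=P_{K_0}\Theta$ satisfies $\|\varphi(t,0)\|<\eps/2$ for all $t\in B(K)$. The set
\[
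Q=\{c:\|\varphi(t,c)\|\ge\eps/2\text{ for some $t$ with }(t,c)\in B(K\oplus C)\}
\]
is weakly compact and does not contain $0$. Since $\varphi$ is uniformly continuous on the compact space $B(K\oplus C)$, there are $w_1,\dots,w_k\in K$ and $\eta>0$ such that, for points of this ball,
\[
\max_i|\ip{t-t'}{w_i}|\le2\eta\quad\Longrightarrow\quad\|\varphi(t,c)-\varphi(t',c)\|\le\eps.
\]
Let $A$ be the map of $K\oplus C\oplus S'$ given by Lemma~\ref{lem:erase} for these data, and put $\Phi=(\Theta\oplus\mathrm{id}_{S'})\circ A$. For $(t,c,m)$ in the unit ball,
\[
P_{K_0}\Phi(t,c,m)=\varphi\bigl(P_KA(t,c,m),c\bigr),
\]
and the argument of $\varphi$ belongs to $B(K\oplus C)$. If $c\notin Q$, all these values have norm less than $\eps/2$. If $c\in Q$, any two of them with the same $c$ and $m$ differ by at most $\eps$, by the choice of $A$.
\end{proof}

\section{The dispersed copies}\label{sec:dispersed}

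We say that a representation $S$ is \emph{dispersed} in $H$ if, for all finite families $(s_i)$ in $S$ and $(w_j)$ in $H$ and every $\eta>0$, there are $u_i\in H$ such that
\begin{equation}\label{eq:dispersed}
|\ip{gu_i}{u_{i'}}-\ip{gs_i}{s_{i'}}|\le\eta,\qquad|\ip{gu_i}{w_j}|\le\eta
\end{equation}
for all $i,i',j$ and all $g\in\Gamma$. Unlike in weak containment, the approximation is uniform over the group. The representation $\Lambda$ is dispersed in itself, as one sees by shifting the second index far to the right.

Two facts from group theory will be needed. By Neumann's lemma \cite{Neumann}, no group is a finite union of left cosets of subgroups of infinite index. By Dietzmann's lemma \cite[14.5.7]{Robinson}, a finite conjugation-invariant set of elements of finite order generates a finite normal subgroup.

\begin{proposition}\label{prop:dispersed}
In every full mixing representation $H$, some ample representation is dispersed.
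\end{proposition}

\begin{proof}
Let $\Delta$ be the normal subgroup of those elements of $\Gamma$ whose conjugacy class is finite. Restrict $H$ to $\Delta$, and let $S_1$ be the induced representation of $\Gamma$. Thus there is a linear isometry $x\mapsto\hat x$ from $H$ into $S_1$, the translates of whose range span a dense subspace, and
\[
\ip{g\hat x}{\hat y}=\mathbf 1_\Delta(g)\ip{gx}y.
\]
This formula shows that $S_1$ is mixing. Let $S=S_1\oplus S_1\oplus\cdots$.

Let $F$ be a finite subgroup of $\Gamma$. By Dietzmann's lemma, $F\cap\Delta$ lies in a finite normal subgroup of $\Gamma$. Since $H$ is full, it follows that every irreducible representation of $F\cap\Delta$ occurs in $H$. Now $S_1$ contains the representation of $F$ induced from the action of $F\cap\Delta$ on $H$. By Frobenius reciprocity, it contains every irreducible representation of $F$. So $S$ is ample.

If \eqref{eq:dispersed} can be achieved for a family $(s_i)$, whatever $(w_j)$ and $\eta$ are, then the same is true for any finite family of linear combinations of translates of the $s_i$. The property also passes to norm limits. So it suffices to consider the family of the vectors $\hat x_i$, $i\le k$, placed in each of the first $k$ copies of $S_1$, where the $x_i$ and the $w_j$ belong to $B(H)$.

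Fix $N$. Choose a finite symmetric set $D\subset\Gamma$ outside which all the numbers $|\ip{gx_i}{x_{i'}}|$ and $|\ip{gx_i}{w_j}|$ are at most $N^{-2}$. We choose $a_1,\dots,a_{kN}\in\Gamma$ successively, so that
\begin{enumerate}
\item[(a)] $a_l$ commutes with every element of $D\cap\Delta$;
\item[(b)] $a_lD\cap a_{l'}D=\emptyset$ for $l'<l$;
\item[(c)] $a_lDa_{l'}^{-1}\cap a_nDa_{n'}^{-1}=\emptyset$ for $l'<l$ and $n'<n<l$;
\item[(d)] $a_l(D\setminus\Delta)a_l^{-1}\cap a_{l'}Da_{l'}^{-1}=\emptyset$ for $l'<l$.
\end{enumerate}
Condition (a) confines $a_l$ to a subgroup of finite index. Conditions (b) and (c) exclude finitely many elements, and (d) excludes finitely many left cosets of centralizers of elements outside $\Delta$. All the excluded sets are left cosets of subgroups of infinite index. By Neumann's lemma they cannot cover a subgroup of finite index, so the choice is possible.

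Split $\{1,\dots,kN\}$ into sets $I_1,\dots,I_k$ of size $N$, and put
\[
u_i^r=\frac1{\sqrt N}\sum_{l\in I_r}a_lx_i\qquad(i,r\le k).
\]
For $g\in\Gamma$ we have
\[
\ip{gu_i^r}{u_{i'}^{r'}}=\frac1N\sum_{l\in I_r,\ l'\in I_{r'}}\ip{a_{l'}^{-1}ga_lx_i}{x_{i'}}.
\]
Call the pair $(l,l')$ \emph{close} if $a_{l'}^{-1}ga_l\in D$. The pairs that are not close contribute at most $1/N$ in total, and each close pair contributes at most $1/N$.

There is at most one close pair with $l'>l$. Indeed, such a pair has $g\in a_{l'}Da_l^{-1}$, so (c) determines $l'$, and then (b) and the symmetry of $D$ determine $l$. The same argument for $g^{-1}$ shows that there is at most one close pair with $l'<l$. It remains to look at the pairs $(l,l)$, which occur only if $r=r'$. If $g\in D\cap\Delta$, then by (a) all of them are close, and together they contribute exactly $\ip{gx_i}{x_{i'}}$. If $g\in\Delta\setminus D$, none is close, again by (a). If $g\notin\Delta$, at most one is close, by (d). Recalling the choice of $D$, we obtain
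\[
\bigl|\ip{gu_i^r}{u_{i'}^{r'}}-\delta_{rr'}\mathbf 1_\Delta(g)\ip{gx_i}{x_{i'}}\bigr|\le\frac5N,
\]
where $\delta_{rr'}$ is the Kronecker symbol. Finally, $ga_l\in D$ means that $g^{-1}\in a_lD$, which by (b) happens for at most one $l$. Hence $|\ip{gu_i^r}{w_j}|\le2/\sqrt N$. Taking $N$ large gives \eqref{eq:dispersed}.
\end{proof}

\section{The general construction}\label{sec:general}

We first move Proposition~\ref{prop:model} from $S$ to $H$.

\begin{proposition}\label{prop:shrink}
Let $K$ and $H$ be mixing, with $H$ full, and suppose that $K=\Lambda$ or $H=\Lambda$. For all finite-dimensional subspaces $K_0\subset K$ and $H_0\subset H$ and every $\eps>0$, there is an admissible map $h$ of $K\oplus H$ such that
\[
\|P_{H_0}h(t,x)-P_{H_0}x\|\le\eps,\qquad\|P_{K_0}h(t,x)-P_{K_0}h(t',x)\|\le2\eps
\]
whenever $(t,x)$ and $(t',x)$ belong to $B(K\oplus H)$.
\end{proposition}

\begin{proof}
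Let $S$ be an ample representation dispersed in $H$, taking $S=\Lambda$ if $H=\Lambda$. Let $\Phi$ be given by Proposition~\ref{prop:model}. It is a composition of time-one maps, whose generators $Y_1,\dots,Y_l$ can be taken on a common subspace $E=E_K\oplus E_S$ of $K\oplus S$, with $K_0\subset E_K\subset K$ and $E_S\subset S$. Let $J:E\to K\oplus S$ be the inclusion.

Apply \eqref{eq:dispersed} to an orthonormal basis of $E_S$, to the first $n$ terms of a dense sequence in $H$, and to $\eta=1/n$. This gives linear maps $\iota_n:E_S\to H$ with $\iota_n^*\iota_n\to\mathrm{id}$. For large $n$, the maps $j_n=\iota_n(\iota_n^*\iota_n)^{-1/2}$ are isometries, and they satisfy
\begin{equation}\label{eq:jn}
\sup_g\bigl\|j_n^*gj_n-P_{E_S}g|_{E_S}\bigr\|\to0,\qquad\sup_g\|j_n^*g^{-1}w\|\to0\quad(w\in H).
\end{equation}
So the isometries $J_n=\mathrm{id}\oplus j_n:E\to K\oplus H$ satisfy $G_{J_n}\to G_J$ uniformly. Let $h_n$ be the composition, in the same order, of the time-one maps defined by $Y_1,\dots,Y_l$ and $J_n$. This is an admissible map of $K\oplus H$. We show that $h=h_n$ works when $n$ is large.

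By Lemma~\ref{lem:count}, the number of nonzero terms in each of the $l$ vector fields is bounded on the unit ball, independently of $n$ for large $n$. Hence, for $w\in H$ and $z\in B(K\oplus H)$,
\[
|\ip{h_n(z)-z}w|\le\mathrm{const}\cdot\sup_g\|j_n^*g^{-1}w\|,
\]
with a constant independent of $n$, $z$ and $w$. By \eqref{eq:jn}, this gives the first inequality for large $n$.

Suppose that the second inequality fails for infinitely many $n$, at points $(t_n,x_n)$ and $(t_n',x_n)$. Passing to a subsequence, we may assume that $t_n\to t$ and $t_n'\to t'$ weakly, that $\|x_n\|\to\rho$, and that $j_n^*g^{-1}x_n$ converges for every $g$. For a finitely supported family $(s_g)$ in $E_S$, \eqref{eq:jn} gives
\[
\Bigl|\lim_n\sum_g\ip{j_n^*g^{-1}x_n}{s_g}\Bigr|\le\rho\lim_n\Bigl\|\sum_ggj_ns_g\Bigr\|=\rho\Bigl\|\sum_ggs_g\Bigr\|.
\]
By the Riesz representation theorem there is $m\in S$ with $\|m\|\le\rho$ and
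\[
j_n^*g^{-1}x_n\longrightarrow P_{E_S}g^{-1}m\qquad(g\in\Gamma).
\]
Both $\|t\|^2$ and $\|t'\|^2$ are at most $1-\rho^2$, so $(t,m)$ and $(t',m)$ belong to $B(K\oplus S)$. Applying Proposition~\ref{prop:stability} $l$ times, we get
\[
P_{K_0}h_n(t_n,x_n)\to P_{K_0}\Phi(t,m),\qquad P_{K_0}h_n(t_n',x_n)\to P_{K_0}\Phi(t',m).
\]
These two limits are at distance at least $2\eps$, contrary to the choice of $\Phi$.
\end{proof}

The last step is the Baire category proof of Bing's shrinking criterion (see \cite{Torunczyk,vanMill}). We give the details, because we need it equivariantly and on all balls at once.

\begin{proposition}\label{prop:bing}
Let $K$ and $H$ be as in Proposition~\ref{prop:shrink}. The projection $p:K\oplus H\to H$ is a limit of norm-preserving conjugacies, uniformly on every ball for the weak topology of the target.
\end{proposition}

\begin{proof}
Put $Z=K\oplus H$. Fix an orthonormal basis $(v_i)$ of $Z$ that is the union of a basis of $K$ and a basis of $H$, and let $|z|=(\sum_i2^{-i}\ip z{v_i}^2)^{1/2}$. This norm induces the weak topology on every ball. Proposition~\ref{prop:shrink}, together with the rescaling $z\mapsto rh(z/r)$, provides for all $r,\eps>0$ a norm-preserving conjugacy $h$ of $Z$ onto itself such that, for $z,z'\in B_r(Z)$,
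\begin{equation}\label{eq:bing}
|ph(z)-p(z)|<\eps,\qquad p(z)=p(z')\ \Longrightarrow\ |h(z)-h(z')|<\eps.
\end{equation}

Consider the maps $f:Z\to H$ that restrict to a continuous map $B_r(Z)\to B_r(H)$ for every $r>0$. With the topology of $|\cdot|$-uniform convergence on balls, they form a completely metrizable space. Let $\mathcal C$ be the closure in this space of the set of maps $p\circ u$, where $u$ is a norm-preserving conjugacy of $Z$ onto itself. Every $f\in\mathcal C$ is equivariant and, by compactness, maps $B_r(Z)$ onto $B_r(H)$ for all $r>0$. Put
\[
\mathcal U_n=\{f\in\mathcal C:|z-z'|<1/n\text{ whenever }z,z'\in B_n(Z)\text{ and }f(z)=f(z')\}.
\]
This set is open in $\mathcal C$, again by compactness.

It is also dense. Given $p\circ u$ and $r\ge n$, take any $\eps>0$ so small that $|u(z)-u(z')|<\eps$ implies $|z-z'|<1/n$ on $B_r(Z)$. Let $h$ satisfy \eqref{eq:bing}, and put $f=p\circ h^{-1}\circ u$. The first condition in \eqref{eq:bing} shows that $f$ is within $\eps$ of $p\circ u$ on $B_r(Z)$. By the second, $f(z)=f(z')$ implies $|u(z)-u(z')|<\eps$ on that ball. So $f\in\mathcal U_n$.

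By Baire's theorem, $\bigcap_n\mathcal U_n$ is dense in $\mathcal C$, which contains $p$. A map $f$ in this intersection is injective and takes each $B_r(Z)$ onto $B_r(H)$. So it is a bijection that preserves the norm, and by compactness it is a homeomorphism on each ball.
\end{proof}

We can now prove Theorem~\ref{thm:main}. Let $H$ be full and mixing. Proposition~\ref{prop:bing} applies both to the projection $\Lambda\oplus H\to H$ and to the projection $H\oplus\Lambda\to\Lambda$. Hence there is a norm-preserving conjugacy $f:H\to\Lambda$. The same applies to $\ell_2(\Gamma)$ in place of $H$, and the theorem follows by composition.

For Theorem~\ref{thm:absorption}, let $K$ be any mixing representation. The map $\mathrm{id}\oplus f$ is a norm-preserving conjugacy from $K\oplus H$ to $K\oplus\Lambda$, and the projection of $K\oplus H$ onto $H$ equals $f^{-1}\circ p\circ(\mathrm{id}\oplus f)$, where $p$ is the projection of $K\oplus\Lambda$ onto $\Lambda$. By Proposition~\ref{prop:bing}, $p$ is a uniform limit of conjugacies on the unit ball. Since $f^{-1}$ is uniformly continuous on the compact space $B(\Lambda)$, so is the projection $B(K\oplus H)\to B(H)$, as required.

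\end{document}
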